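\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\mat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}
\title{On the image of the Burau representation of $B_n$ for large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that for every sufficiently large $n$, the image of the Burau representation of the $n$-strand braid group is the unitary group over $\Z[t,t^{-1}]$ proposed by Salter. This answers Salter's question, and solves Birman's 1974 problem of characterizing Burau matrices, for all but finitely many $n$.
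\end{abstract}

\section{Introduction}

Let $\La=\Z[t,t^{-1}]$. The \emph{Burau representation} $\beta_n:B_n\to\GL(n,\La)$ sends the $i$-th Artin generator to
\[
\sigma_i:=I_{i-1}\oplus\begin{pmatrix}1-t&1\\ t&0\end{pmatrix}\oplus I_{n-i-1}.
\]
It has a nontrivial kernel for $n\ge5$ by the work of Moody \cite{Mo}, Long--Paton \cite{LP} and Bigelow \cite{Big}, and a recent preprint of Bharathram--Birman--Brendle \cite{BBB} gives faithfulness for $n=4$. Much less is known about its image. Birman \cite[Problem 14]{Bir} asked which matrices over $\La$ are Burau matrices, and Squier \cite{Sq} found an invariant hermitian form. The images of certain specializations at roots of unity were shown to be arithmetic by A'Campo \cite{AC} and Venkataramana \cite{Ve}.

Salter \cite{Sa} proposed an answer to Birman's problem. Write $\bar f(t)=f(t^{-1})$ and $A^*=\bar A^T$. Let $J_n$ have entries $1$ on the diagonal, $-t$ below it and $-t^{-1}$ above it. Put $\omega_n=(1,t,\dots,t^{n-1})^T$ and $\ep=(1,\dots,1)$. The \emph{target group} is
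\[
\Gamma_n:=\{A\in\GL(n,\La):\ A\omega_n=\omega_n,\ \ep A=\ep,\ A^*J_nA=J_n,\ A(1)\text{ is a permutation}\}.
\]
Salter proved that for $n\ge5$ and every $j$, each element of $\Gamma_n$ is congruent to a Burau matrix modulo $(t-1)^j$. In the first arXiv version of \cite{Sa} he conjectured that $\beta_n(B_n)=\Gamma_n$ for $n\ge5$; the published version asks the question for the central quotients. Lee gave a negative answer for $n=3$ \cite{L3}, and for $n=4$ assuming faithfulness \cite{L4}. In \cite{Lp} he settled the analogue modulo $p$ for $n=3$. We know of no $n\ge5$ for which the question had been decided.

\begin{theorem}\label{main}
There is an integer $n_0$ such that $\beta_n(B_n)=\Gamma_n$ for every $n\ge n_0$.
\end{theorem}

Let $S$ be the lower unitriangular matrix with all entries below the diagonal equal to $1-t$. By Lemma \ref{target}, the theorem says that for $n\ge n_0$ a matrix $A$ over $\La$ is a Burau matrix if and only if its column sums are $1$ and $A^*SA=S$. In particular, membership in the Burau image is decidable and $\Gamma_n$ is finitely generated. We do not compute $n_0$, and the cases $5\le n<n_0$ remain open.

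Our starting point is the method of Lee's structure theorems \cite{L3,Lp}. Over a field of coefficients, he lowers the degree of a unitary matrix of rank two by one \emph{elementary generator} at a time. This works in any rank (Lemma \ref{structure}; compare the factorization of polynomial loops \cite{PS}), but the generators have denominators. In Section 4 we run the reduction with denominators prime to a given set and patch the results. It follows that every Laurent polynomial that is small near $t=1$ can be produced with a number of strands independent of its degree and height.

Several other ideas are borrowed. The use of auxiliary strands imitates block encodings in quantum computation \cite{GSLW}. The use of scaled sublattices in Section 6 follows Hsia--Kitaoka--Kneser \cite{HKK}. Section 7 uses Wall's parametrization of isometries \cite{Wa} and is modeled on algebraic unknotting \cite{BF}.

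Section 2 sets up the form and the degree reduction. Section 3 constructs braids with prescribed entries, and Section 4 makes the number of strands uniform. Section 5 shows that a fixed $\Gamma_k$ normalizes $\beta_n(B_n)$ for large $n$. Section 6 shows that $\beta_n(B_n)$ is normal in $\Gamma_n$ with abelian quotient. Section 7 shows that this quotient is trivial.

\section{Preliminary Results}

Put $z=1-t$, so that $\bar z=-t^{-1}z$. Put $x=z\bar z=z+\bar z$ and $R=\Z[x]$. Then $\La=R\oplus zR$, and we call the elements of $R$ \emph{real}. We write $|f|^2=f\bar f$, and $f(1)$ always means the value at $t=1$.

Let $V_k=\La^k$, with $V_k\subset V_{k+1}$ by appending a zero. Let $L_k=\ker\ep\subset V_k$, $u_i=e_i-e_{i+1}$ and $E_k=\beta_k(B_k)$. The form $\ip{v,w}=v^*Sw$ satisfies
\begin{equation}\label{form}
\ip{v,w}-t\overline{\ip{w,v}}=z\,\overline{\ep(v)}\ep(w),\qquad
\ip{v,\omega_k}=\overline{\ep(v)},\qquad \ip{u_i,v}=tv_i-v_{i+1}.
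\end{equation}
Moreover $\ip{v,w}=0$ if the support of $v$ precedes that of $w$. By \eqref{form},
\[
Q(v):=\bigl(\ip{v,v}-|\ep(v)|^2\bigr)/(1+t)
\]
is a quadratic form over $R$. If $\ep(w)=0$ and $w$ is supported on an interval where $v$ vanishes, then $v$ and $w$ are orthogonal in both orders, and $Q(v+w)=Q(v)+Q(w)$.

\begin{lemma}\label{target}
We have $\Gamma_n=\{A:\ep A=\ep,\ A^*SA=S\}$. The stabilizer of $e_n$ is $\Gamma_{n-1}$.
\end{lemma}
\begin{proof}
We have $J_n=(1+t^{-1})S-t^{-1}\ep^T\ep$. If $A$ preserves $\ep$ and $S$, it fixes $\omega_n$ by \eqref{form}, and $A(1)$ is an orthogonal integer matrix with column sums $1$. Finally $V_{n-1}=\{v:\ip{v,e_n}=0\}$.
\end{proof}

\begin{definition}
A \emph{point} is a vector $q$ with $\ep(q)=1$ and $Q(q)=0$. A \emph{root} is a vector $u$ with $\ep(u)=0$ and $Q(u)=1$. If $\ep(u)=0$ and $Q(u)$ is a nonzero constant, put
\[
r_u(v)=v-\ip{u,v}u/Q(u),\qquad\text{so that}\qquad r_u^{-1}(v)=v-t^{-1}\ip{u,v}u/Q(u).
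\]
For $u\in\Q^k$ we call the isometry $r_u$ an \emph{elementary generator}.
\end{definition}

Thus $\sigma_i=r_{u_i}$. If $q\in V_k$ is a point, then $q-e_{k+1}$ is a root whose reflection sends $e_{k+1}$ to $q$. On adjacent coordinates,
\begin{equation}\label{moves}
\sigma(a,b)=(b+za,\ ta),\qquad \sigma^{-1}(a,b)=(t^{-1}b,\ a+\bar zb).
\end{equation}
So a braid can move a zero coordinate anywhere without changing the others. We say that it \emph{inserts} or \emph{deletes} a zero. The \emph{block swap} $c\in E_{k+l}$ is
\[
c(v,w)=(w+z\ep(v)\omega_l,\ t^lv)\qquad(v\in V_k,\ w\in V_l).
\]
It satisfies $c(g\oplus h)c^{-1}=h\oplus g$ for $g\in\Gamma_k$ and $h\in\Gamma_l$.

Let $\Gamma_k^\Q$ be the group over $\Q[t,t^{-1}]$ preserving $\ep$ and $S$.

\begin{lemma}\label{structure}
The elementary generators generate $\Gamma_k^\Q$, and this group is transitive on the points over $\Q[t,t^{-1}]$.
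\end{lemma}
\begin{proof}
Let $C$ be the lower triangular matrix of ones, so $S=C-t(C-I)$. For constant $u$ with $\ep(u)=0$ we have $\ip{u,v}=u^TCv+t\,v^TCu$ and $Q(u)=u^TCu=|u|^2/2$.

Let the degrees occurring in a point $v$ range from $-D'\le0$ to $D\ge0$, with extreme coefficients $b$ and $a$ respectively. If $D+D'>0$, the lowest term of $\ip{v,v}=1$ gives $a^TCb=0$. If $D>0$, then $\ep(a)=0$, and $r_a^{-1}$ lowers $D$ without raising $D'$. If $D'>0$, then $r_b$ lowers $D'$ without raising $D$. A constant point $v\neq e_1$ equals $r_{v-e_1}^{-1}e_1$. So the generated group is transitive, and generation follows by induction on $k$.
\end{proof}

An \emph{arc} is a set $\J=\{e^{i\theta}:0\le\theta\le\theta_0\}$ with $0<\theta_0\le1/2$. It is \emph{$k$-definite} if $Q$ is positive definite on $\ker\ep\subset\mathbb C^k$ at every $t\in\J$. This holds for short arcs, since $Q=|v|^2/2$ at $t=1$. The points in $\mathbb C^k$ then form a sphere bundle over $\J$. The next lemma is classical \cite{Fe}.

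\begin{lemma}\label{weier}
Let $K\ni0$ be a compact subset of the open unit disc, invariant under conjugation, with empty interior and connected complement. Let $f$ be continuous on $K$, with $f(0)=0$ and $f(\bar\zeta)=\overline{f(\zeta)}$. For each $N\ge1$, $f$ is a uniform limit of elements of $N\zeta^N\Z[\zeta]$.
\end{lemma}
\begin{proof}
We may assume that $f$ vanishes near $0$. Take $l$ large. Approximate $f/\zeta^l$ by a real polynomial using Mergelyan's theorem, and round the coefficients to multiples of $N$. The rounding changes the approximation to $f$ by at most $N\sum_{i\ge l}|\zeta|^i$.
\end{proof}

Taking $\zeta=z$, a continuous function on an arc with an integer value at $1$ can be approximated by elements of $\La$ with the same value at $1$. We may also prescribe their residues modulo any ideal of finite index comaximal with $z$. Taking $\zeta=x$, the same holds for real functions and $R$.

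\section{Good Points and Good Roots}

From now on $n$ is large, and $\Delta_k:=\Gamma_k\cap E_n$ for $k\le n$. An element of $\Delta_k$ acts on $k$ coordinates, although a braid representing it may use all $n$ strands. By block swaps, its copy on any $k$ consecutive coordinates also lies in $E_n$.

The word \emph{bounded} means bounded independently of $n$. Each lemma below turns given bounds on its input into bounds on its output, and holds once $n$ exceeds these. In an induction of unbounded length, we check that the bounds return to fixed values after each step. Hence only finitely many conditions on $n$ arise.

\begin{definition}
A root $u$ is \emph{good} if $r_u\in E_n$. A point $q\in V_k$ is \emph{good} if $q-e_{k+1}$ is good; by \eqref{moves} this does not depend on $k<n$.

A \emph{monomial} is a product of boundedly many entries of matrices in $\Delta_k$, with $k$ bounded. An \emph{expression} is a sum of boundedly many monomials with signs. An element of $\La$ is \emph{deep} if it is $z^{30}$ times an expression. In this section and the next, $a\equiv b$ means that $a-b$ is deep, unless a modulus is given.
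\end{definition}

Every fixed polynomial is an expression. Expressions are closed under conjugation, since $g^*=Sg^{-1}S^{-1}$. The group $\Delta_k$ with $k<n$ preserves goodness. The coordinates of a good point in $V_k$ are entries of a matrix in $\Delta_{k+1}$.

\begin{lemma}\label{prescribe}
Let $h_1,\dots,h_k$ be expressions, with $k$ bounded. Then some good point of bounded support begins with $(z^6h_1,\dots,z^6h_k)$.
\end{lemma}
\begin{proof}
The points $(z,t)$ and $(t^{-1},\bar z)$ are good. We use three operations on good points.
\begin{description}
\item[(a)] Replace a coordinate $h$ by the block $hq$, where $q$ is a good point. To do so, insert zeros and apply a copy of the reflection in $q-e_{l+1}$, where $q\in V_l$.
\item[(b)] Move a coordinate to the left by $\sigma^{-1}$'s. It is multiplied by $t^{-1}$ at each step. Only the coordinates that it passes are otherwise changed.
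\item[(c)] Move a coordinate $h$ to the first place by $\sigma$'s. It becomes $h+zs$, where $s$ is the sum of the coordinates before it.
\end{description}
Put $a=t^{-2}z^2$. By (a), the point $(t^{-1}z,z\bar z,t)$ is good, and by (b) so is a point $(-a,*,t)$. By (a), some good point begins with $a$. Substitute it into the coordinate $t$ and use (b). This gives a good point $(-a,a,\dots)$.

Suppose that $h$ is the last coordinate of a good point. Substitute that point into the coordinate $a$. The coordinates before $ah$ then have sum $-ah$, so (c) gives the first coordinate $tah=t^{-1}z^2h$.

Let $\mu$ be a monomial with a sign. By (a), $z\mu$ times a power of $t$ is a coordinate of a good point. Move it to the right by $\sigma$'s and substitute $(z,t)$ repeatedly. This shows that $t^iz\mu$ is a last coordinate for all $i$ above a bounded threshold. Hence $t^iz^3\mu$ is a first coordinate for all large $i$. Substituting $(t^{-1},\bar z)$ gives this for every $i$, with support bounded in terms of $i$.

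Now suppose that $t^if_1,\dots,t^if_m$ are first coordinates for every $i$. Start from the good point $(z,zt,\dots,zt^{m-1},t^m)$. Substitute into its first $m$ coordinates in turn, each time moving the first new coordinate to the next free place by (b). Choosing the exponents $i$ in turn, we get a good point beginning with $(zf_1,\dots,zf_m)$. Insert a zero after these and apply (c) to it. This gives the first coordinate $z^2\sum f_j$. So $z^5h$ is a first coordinate for every expression $h$. Listing once more proves the lemma.
\end{proof}

\begin{corollary}\label{correct}
Let $k$ be bounded. The vectors below can be chosen with bounded support and with expressions as coordinates.
\begin{description}
\item[(a)] There is a good root beginning with any given $(z^6h_1,\dots,z^6h_k)$, where the $h_i$ are expressions, whose last nonzero coordinate is $-1$ and lies beyond place $k$.
\item[(b)] If $h$ is $z^6$ times an expression, there is a vector $Y(h)$ with $\ep=0$, $Q=1-|h|^2$ and last coordinate $-1$.
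\item[(c)] If $p\in V_k$ is a good point and $y\in V_k$ is a vector of expressions, some good root begins with $p+z^{12}y$.
\end{description}
\end{corollary}
\begin{proof}
For (a), append $-1$ to the point of Lemma \ref{prescribe}. For (b), take a good point $(h,-h,p')$ and put $Y(h)=(p',-1)$. For (c), put $w=p-e_{k+1}$. By (a), choose a good root $a$ beginning with $z^6y$, and choose its $(k+1)$-st coordinate so that $\ip{a,w}=-z^6$. Then $r_aw=w+z^6a$ is as required.
\end{proof}

The next two lemmas recover good vectors whose support does not depend on the bounds of the input.

\begin{lemma}\label{copy}
Let $q\in V_k$ be a point, with $k$ bounded. Suppose that the first $k$ coordinates of some good point of bounded support are $\equiv q$. Then the root $(q,-q)\in L_{2k}$ is good. The coordinates of $q$ are expressions with bounds depending only on $k$.
\end{lemma}
\begin{proof}
Insert $k$ zeros and use Corollary \ref{correct}(c) to get a good root $w=(q,0,\gamma)$. By a block swap, $w'=(0,q,\gamma)$ is good. We have $\ip{w',w}=\ip{w,w}-1+z=1$. Hence $v:=r_{w'}w=(q,-q)$ is good. Finally $vv^*=(I-r_v)S^{-1}$, and the sum of the first $k$ columns of this matrix is $v$.
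\end{proof}

\begin{lemma}\label{transfer}
Let $p,q\in V_k$ be points, with $k$ bounded. If $p$ is good and $q\equiv p$, then $q$ is good.
\end{lemma}
\begin{proof}
After increasing $k$ by one and applying an element of $\Delta_k$, we may assume $p=e_1$. Put $v=q-e_{k+1}$ and $\delta=\sigma_1\cdots\sigma_k$. Define $y\in V_{k+1}$ by $y_1=0$ and $y_{i+1}=ty_i-v_{i+1}$. Then $\delta y=y+v$ and $y\equiv e_{k+1}$. The element $f=1+\ip{v,y}$ is deep. Since $\delta$ is an isometry, $f+t\bar f=0$, so $f=z\rho$ with $\rho$ real. Put
\[
\alpha_2=zx^6,\quad \alpha_3=-\rho/x^7,\quad \alpha_1=\alpha_2+\alpha_3,\quad (s_1,s_2,s_3)=(1,-1,-1).
\]
Each $\alpha_i$ is $z^{12}$ times an expression, and $\sum s_i|\alpha_i|^2=-\rho$.

By Corollary \ref{correct}(a), choose successively good roots $a_1,a_2,a_3$ vanishing in the first $k$ places, with
\[
\ip{a_i,v}=-s_iz\alpha_i,\qquad \ip{a_i,a_j}=0\quad(i\ne j).
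\]
The first condition fixes the $(k+1)$-st coordinate. The others are triangular in the coordinates at the places where the earlier roots end. Using those places in the same way, Corollary \ref{correct}(c) gives a good root $w_1$ beginning with $y$ such that
\[
\ip{a_1,w_1}=-t\alpha_1,\qquad \ip{a_2,w_1}=-\alpha_2,\qquad\ip{a_3,w_1}=-\alpha_3 .
\]
Put $g=\prod r_{a_i}^{s_i}$ and $w=w_1+\sum\alpha_ia_i$. Substitution gives
\[
gw=w_1,\qquad \delta w_1=w_1+v,\qquad g(w_1+v)=w+v .
\]
So $w$ and $w+v$ are good. Also $\ip{v,w}=-1+z\rho+z\sum s_i|\alpha_i|^2=-1$. Hence $\ip{w,w+v}=1$, and $v=r_w(w+v)$ is good.
\end{proof}

\section{Small Polynomials}

This section proves the following theorem.

\begin{theorem}\label{small}
Let $\J$ be an arc and $C>0$. Every $h\in\La$ with $|h|\le C|z|^{200}$ on $\J$ is deep, with bounds depending only on $\J$ and $C$.
\end{theorem}

\begin{definition}
A vector $h=(h_1,\dots,h_m)$ of expressions is \emph{carried} if some good root of bounded support, with expressions as coordinates, begins with a vector $\equiv(1,-1,h_1,-h_1,\dots,h_m,-h_m)$.
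\end{definition}

This property depends only on $h$ modulo deep vectors.

\begin{lemma}\label{linear}
Let $h$ and $h'$ be carried.
\begin{description}
\item[(a)] We may permute or delete coordinates of $h$, append zeros, and multiply any coordinate by $-1$ or $t^{\pm1}$. The result is carried.
\item[(b)] If $h^*h'\equiv0$, then $h+h'$ is carried.
\item[(c)] If $\mu$ is a monomial, then $\mu h$ is carried.
\end{description}
\end{lemma}
\begin{proof}
All computations are modulo deep vectors. Write $\hat h=(h_1,-h_1,\dots)$. The tail $\gamma$ of a carrying root $(1,-1,\hat h,\gamma)$ has $\ep(\gamma)\equiv0$.

(a) A block swap with a zero multiplies a pair $(h_i,-h_i)$ by $t$, and $\sigma$ multiplies it by $-t$. Block swaps permute pairs up to powers of $t$. The last pair may be regarded as part of the tail.

(b) Insert zeros so that the two roots become
\[
w\equiv(1,-1,0,\hat h,\gamma,0),\qquad w'\equiv(0,1,-1,\hat h',0,\gamma').
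\]
Then $\ip{w,w'}\equiv-1+(1+t)h^*h'\equiv-1$, so $r_ww'\equiv w+w'$. Move its second coordinate, which is deep, to the far right.

(c) By Lemma \ref{prescribe}, operations (a) and (b), there is a good point $p=(0,\mu',\dots)\in V_l$, where $\mu'$ is $\mu$ times a bounded power of $t$. Put $y=p-e_{l+2}$. Then $y=gu_{l+1}$ for some $g\in\Delta_{l+1}$, and $\ip{u_1,y}=-\mu'$. Insert zeros so that the carrying root is $w\equiv u_1+N$, with $N=(0,\hat h,\gamma)$ supported beyond place $l+2$. Then $r_wy\equiv r_{u_1}y+\mu'N$. Hence $g^{-1}r_{u_1}^{-1}r_wy\equiv u_{l+1}+\mu'N$, and (a) finishes the proof.
\end{proof}

Put $d_0=x^{15}$, which is deep, and $D=15(1-15d_0^2)$. Define $C_M,s_M\in R$ by
\[
C_M+2s_M\sqrt{-D}=\bigl(1-30d_0^2+2d_0\sqrt{-D}\bigr)^M .
\]
Then $C_M^2+4Ds_M^2=1$, and
\begin{equation}\label{patch}
d_0=C_Ms_{M+1}-C_{M+1}s_M .
\end{equation}

\begin{lemma}\label{pell}
The polynomials $C_M$, $s_M$ and $s_{pM}/(ps_M)$, for $p=3,5$, are expressions with bounds independent of $M\ge1$.
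\end{lemma}
\begin{proof}
Let $y$ be the sum of $Y(15d_0)$ and $14$ roots $u_i$, in disjoint blocks beyond place $2$. Then $Q(y)=D$. For real $\lambda$ we have $Q(e_1-\lambda u_1)=\lambda^2-\lambda$. So $q_M=e_1-\lambda_Mu_1+s_My$ is a point, where $C_M=1-2\lambda_M$. We have $q_0=e_1$ and
\[
\lambda_{M+1}=\lambda_M+15d_0^2C_M+2Dd_0s_M,\qquad s_{M+1}=s_M-30d_0^2s_M+d_0C_M .
\]
By induction and Lemma \ref{transfer}, all $q_M$ are good, and they have a common support. Since $p$ divides $D$, the binomial theorem shows that $s_{pM}/(ps_M)$ is a fixed integer polynomial in $C_M$, $s_M$ and $D/p$.
\end{proof}

Fix $p\in\{3,5\}$, $j\in\{30,31\}$ and $N\ge0$. Put $d=p^Nz^j$ and $\xi=|d|^2$. Let $\tau$ be a variable with $\bar\tau=\tau^{-1}$ and $\tau+\tau^{-1}=2-\xi$. A vector $X\in\Z[1/p][\tau^{\pm1}]^m$ is uniquely $a+(\tau-1)b_0$ with $a,b_0\in\Z[1/p][\xi]^m$. Put $b=db_0$ and $[X]=(a,b)$. Then
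\begin{equation}\label{tau}
X^*X=a^Ta-\bar d\,a^Tb+b^*b,\qquad [\tau X]=\bigl(a-\bar db,\ da+(1-\xi)b\bigr).
\end{equation}
In particular, $\tau^{\pm1}$ act by matrices $\equiv I$.

\begin{lemma}\label{reset}
Let $a\in R^m$, and let $b\in\La^m$ with $\bar db$ real. Suppose that $(a,b)$ is carried, and that $a^Ta-\bar da^Tb+b^*b=\alpha^2$ with $\alpha$ real and deep. Then $(a,b)$ is carried with bounds depending only on $m$, $d$ and the bounds for $\alpha$.
\end{lemma}
\begin{proof}
Let $q$ be the concatenation of the blocks
\[
(1-2\alpha^2,\ 2\alpha^2),\qquad a_iu_1+\bar db_iu_2,\qquad b_i\bigl((1-\xi)u_1,\ dY(d)\bigr),\qquad \alpha Y(2\alpha),
\]
where $1\le i\le m$. Their values of $Q$ are
\[
4\alpha^4-2\alpha^2,\qquad a_i^2-\bar da_ib_i+\xi|b_i|^2,\qquad(1-\xi)|b_i|^2,\qquad\alpha^2-4\alpha^4 .
\]
These sum to $0$, so $q$ is a point. If $w$ carries $(a,b)$, then $r_we_2\equiv e_2+w$ is a good point. After inserting zeros, it begins with a vector $\equiv q$. By Lemma \ref{copy}, the root $(q,-q)$ is good, and the coordinates of $q$ have bounds as stated. So do $a_i$, which is a coordinate, and $b_i=(1-\xi)b_i+\bar d\cdot db_i$. The first coordinate of $-q$ is $\equiv-1$. Move it to the second place by a block swap, and apply Lemma \ref{linear}(a).
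\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $e\in\{1,2\}$. Consider vectors $X\in\Z[1/p][\tau^{\pm1}]^m$ with $m\le76$ and $X^*X=c^2$. Here $c\in\Z[1/p]\cap[0,1]$, and $c=1$ if $e=1$. Call $X$ \emph{$e$-attained} if $d_0^es_M[X]$ is carried, with the bounds of Lemma \ref{reset}, for all $M$ divisible by a sufficiently high power of $p$. The power may depend on $X$, but the bounds may not. This requires $\alpha=d_0^es_Mc$ to be deep with fixed bounds. For $e=1$ that is Lemma \ref{pell}. For $e=2$ it is Claim 2 below, whose proof uses only $e=1$.

\medskip\noindent\emph{Claim 1. If $X$ is $e$-attained, $m\le19$, and $\nu\in\Z[1/p]^4$ is a unit vector, then $\nu\otimes X$ is $e$-attained.}

\smallskip
Regard $\nu$ as a quaternion. A quaternion with integer coordinates and norm $p^{2l}$ is a product of $2l$ such quaternions of norm $p$ \cite[\S2.6]{DSV}. So it suffices to pass from a vector $X'$ of quaternions to $\mathfrak qX'/p$, where $\mathfrak q$ is integral of norm $p^2$. Put $h=d_0^es_M[X']$. Then
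\[
d_0^es_{pM}[\mathfrak qX'/p]=\frac{s_{pM}}{ps_M}\,\mathfrak qh .
\]
This is a bounded sum of monomial multiples of $\pm h,\pm\mathbf ih,\pm\mathbf jh,\pm\mathbf kh$. We have $h^*h\equiv\alpha^2\equiv0$. Also $h^*\mathbf ih=h^*\mathbf jh=h^*\mathbf kh=0$, because these units act by skew matrices, and each half of $h$ is a scalar multiple of a real vector. Apply Lemma \ref{linear}, and then Lemma \ref{reset} to restore the bounds. This proves Claim 1.

\medskip
Call $c\in\Z[1/p]\cap[-1,1]$ \emph{admissible} if it is even, or congruent to $3$ modulo $8$. By the three-square theorem, such a $c$ is a coordinate of a unit vector $\nu$. Every $c\in\Z[1/p]$ with $|c|\le8$ is a sum of at most $20$ admissible numbers. The vector $X=(1)$ is $1$-attained, since $d_0s_M$ is deep. So Claim 1 gives the following.

\medskip\noindent\emph{Claim 2. If $c\in\Z[1/p]$ and $|c|\le8$, then $d_0s_Mc$ is an expression with fixed bounds, for all $M$ divisible by a high power of $p$.}

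\medskip
From now on $e=2$. Let $X$ be attained, with $m\le19$. By Claim 1, deletion of coordinates and Lemma \ref{reset}, $cX$ is attained for every admissible $c$. Consequently, for $M$ as before,
\begin{equation}\label{scal}
d_0^2s_M[cX]\text{ is a vector of expressions with fixed bounds}\qquad(c\in\Z[1/p],\ |c|\le8).
\end{equation}

\noindent\emph{Claim 3. Let $g\in\Z[1/p][\xi]$ satisfy $|g|\le1$ for $0\le\xi\le4$. Let $\Sigma$ be a finite set of primes with $2\in\Sigma$ and $p\notin\Sigma$. Then $cg$ is a coordinate of an attained vector of length $19$, for some $c\in\Z[1/p]\cap[1/4,1]$ prime to $\Sigma$.}

\smallskip
By Pourchet's theorem \cite{Po}, a nonnegative polynomial in $\Q[y]$ is a sum of five squares. Substitute $\xi=4y^2/(1+y^2)$ and apply this to $(1+y^2)^{2l}(1-g^2)$ with $l$ large. Average over $y\mapsto-y$, which separates even and odd parts. Since $|\tau-\tau^{-1}|=4|y|/(1+y^2)$, we obtain $1-g^2=Y^*Y$ with $Y\in\Q[\tau^{\pm1}]^{10}$.

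Choose $\beta\in\Z[1/p]\cap(3/4,1)$ such that $\beta$ and $\beta Y$ are divisible by every prime in $\Sigma$. By the four-square theorem, choose $\gamma\in\Z[1/p]^4$ and $\nu\in\Z[1/p]^5$ with $|\gamma|^2=1-\beta^2$ and $|\nu|^2=\beta^2$, where $\nu_1\in(1/2,3/4)$ is prime to $\Sigma$. For large $l$,
\[
X=(\gamma,\ \tau^l\beta Y,\ \tau^lg\nu)=\sum_{i\ge0}X_i\tau^i
\]
is a polynomial in $\tau$ with $X^*X=1$. Its denominators are prime to $\Sigma$. Modulo every prime in $\Sigma$, we have $X_0\cdot X_0=1$, and all other $X_i\cdot X_k$ vanish.

We now reduce the degree. Let $P$ be the orthogonal projection on the line of $X_0$. Its denominators are prime to $\Sigma$. If $X$ is not constant, its top coefficient is orthogonal to $X_0$. So $X'=PX+\tau^{-1}(I-P)X$ is a polynomial of lower degree with $X'^*X'=1$. Modulo each prime in $\Sigma$ its coefficients are $X_0+X_1,X_2,X_3,\dots$. So it has the same properties as $X$, and we may repeat. Thus $X$ is obtained from a constant unit vector by applying matrices $I+(\tau-1)(I-P_i)$, and all denominators involved are prime to $\Sigma$.

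Choose admissible numbers $c_0,c_1,\dots$ prime to $\Sigma$, with product at least $1/2$. Require that $c_0$ times the constant vector, and each $c_iP_i$, be defined over $\Z[1/p]$. This is possible because congruence classes in $\Z[1/p]$ are dense in $\mathbb R$. By Claim 2, $c_0$ times the constant vector is attained. If $Z$ is attained, put
\[
Z'=c_iZ+(\tau-1)c_i(I-P_i)Z .
\]
By \eqref{tau} and \eqref{scal}, $d_0^2s_M[Z']\equiv d_0^2s_M[c_iZ]$. So $Z'$ is attained by Lemma \ref{reset}. Likewise $\tau^{-1}Z$ is attained. Hence $\tau^{-l}(\prod c_i)X$ is attained, which proves Claim 3.

\medskip
Apply Claim 3 twice, to get $c$ and $c'$ that are coprime in $\Z[1/p]$. Write $bc+b'c'=1$ in $\Z[1/p]$. By density we may take $|b'|\le1$, and then $|b|\le8$. By \eqref{scal}, $d_0^2s_Mg$ is an expression with fixed bounds whenever a high power of $p$ divides $M$.

Fix $0<\delta\le1/3$. Let $g\in\Z[x^j]$ satisfy $|g|\le1$ on $[0,\delta]$. Choose $N$ with $p^{2N}\delta^j\ge4$ for both primes $p$. Choose $M$ divisible by a high power of $3$, with $M+1$ divisible by a high power of $5$. By \eqref{patch}, $d_0^3g$ is an expression with bounds depending only on $\delta$.

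Next let $a\in R$ satisfy $|a|\le1$ on $[0,\delta]$. Let $K_j$ be the union of the rotations of $[0,\delta]$ by $j$-th roots of unity. Then $K_{30}\cap K_{31}=[0,\delta]$, and $|a|\le2$ in a complex neighborhood of $0$. Take a continuous function with values in $[0,1]$ that is $0$ on $K_{30}$, and is $1$ on the rest of $K_{31}$ outside this neighborhood. Approximate it by $\chi\in\Z[x]$ using Lemma \ref{weier}. Then $a_{30}=\chi a$ and $a_{31}=(1-\chi)a$ satisfy $|a_j|\le3$ on $K_j$.

Write $a_j=\sum_{i<j}x^ig_{ij}$ with $g_{ij}\in\Z[x^j]$. Averaging over roots of unity gives $|x^ig_{ij}|\le3$ on $[0,\delta]$, so $|x^jg_{ij}|\le1$ there. Hence $d_0^3x^{31}a$ is an expression.

Finally, write $xh/z^{200}=a+zb$ with $a,b\in R$. Then $|a|,|b|\le1$ on an interval $[0,\delta]$ depending only on $\J$ and $C$. So $x^{77}h/z^{200}$ is an expression, and $h$ is deep.
\end{proof}

\section{Approximation of Points}

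\begin{lemma}\label{squares}
For each arc $\J$ there is $k=k(\J)$ with the following property. If $h\in R$ and $|h|\le x^{100}$ on $\J$, then $2+h=Q(Y)$ for some $Y\in L_k$ having a coordinate $-1$.
\end{lemma}
\begin{proof}
By Theorem \ref{small}, $h$ is deep. Put $\alpha=zx^3$ and $\beta=h/x^4$. Concatenate $Y(\alpha)$, $Y(\beta)$ and $(\alpha+\beta)u_1$. The value of $Q$ is $2+(\alpha+\bar\alpha)\beta=2+h$.
\end{proof}

The next lemma corrects an approximate solution $p$ of $Q(p)=T$ in a direction $a$. It is applied with $Q(p-\lambda a)-T=E-b\lambda+c\lambda^2$ for $\lambda\in R$.

\begin{lemma}\label{complete}
Let $c_1,c_2\in R$ be nonzero and without common factor, and put $\mathfrak b=R\cap(c_1^2,c_2^2)R[1/x]$. Let $E\in\mathfrak b$ and $b,c\in R$ satisfy $E(1)=0$ and $b(1)=1$, and suppose that $|1-b|<1/4$ and $|cE|<1/16$ on $\J$. For every large $l$ there are $\lambda\in\mathfrak b$ and vectors $Y_1,Y_2$ as in Lemma \ref{squares} such that
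\[
E-b\lambda+c\lambda^2+x^l\bigl(c_1^2Q(Y_1)+c_2^2Q(Y_2)\bigr)=0
\]
and $|\lambda|\le2|E|+4x^l(c_1^2+c_2^2)$ on $\J$.
\end{lemma}
\begin{proof}
Put $E'=E+2x^l(c_1^2+c_2^2)$, with $l$ so large that $|cE'|<1/16$. Define $\lambda_0=0$, $F_i=E'-b\lambda_i+c\lambda_i^2$ and $\lambda_{i+1}=\lambda_i+F_i$. By induction, $\lambda_i,F_i\in E'R$ and $|\lambda_i|\le2|E'|$. Also
\[
F_{i+1}=F_i\bigl(1-b+c(\lambda_i+\lambda_{i+1})\bigr).
\]
The last factor has absolute value at most $|1-b|+4|cE'|$, which is at most $1/2$ and is $O(x)$. The ideal $(c_1^2,c_2^2)$ has finite index, so it contains $x^e\mathfrak b$ for some $e$. Hence for large $i$,
\[
F_i=x^{l+100}(c_1^2h_1+c_2^2h_2)\qquad\text{with }h_1,h_2\in xR,
\]
and the bracket is as small as we like on $\J$. The $c_i$ have no common zero. So adding a continuous multiple of $(c_2^2,-c_1^2)$ to $(h_1,h_2)$ makes both entries equal and small. By Lemma \ref{weier}, a polynomial multiple achieves $|h_1|,|h_2|\le1$. Take $\lambda=\lambda_i$, $Q(Y_1)=2-x^{100}h_1$ and $Q(Y_2)=2-x^{100}h_2$.
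\end{proof}

\begin{lemma}\label{approx}
For each $k\ge3$ there are $k'$ and a $k'$-definite arc $\J_k$ with the following property. Let $y$ be a continuous family of points of $\mathbb C^k$ over $\J_k$, with $y-e_i=o(|z|^j)$ at $t=1$ for some $i$ and $j\ge0$. For every $\eta>0$ there is a point $q\in V_{k'}$ with $|q-y|\le\eta|z|^j$ on $\J_k$.

Given finitely many maximal ideals of $R$ not containing $x$, we may also require $q$ to be congruent to a chosen basis vector of $V_k$ modulo each.
\end{lemma}
\begin{proof}
Fix a $k$-definite arc $\J$. Put $k'=k+2k(\J)$, and let $\J_k\subset\J$ be $k'$-definite. Extend $y$ over $\J$. Choose $c_1,c_2$ without common factor in all the given ideals.

The spheres of points are smooth. So Lemma \ref{weier} gives $a\in L_k$ such that the derivative of $Q$ at $y$ along $a$ is close to $1$, and $a(1)=e_i-e_{i'}$ with $i'\ne i$. It also gives $p\in V_k$ with $\ep(p)=1$ such that $(p-y)/z^j$ is small and vanishes at $1$. We may take $p$ congruent to a basis vector modulo a high power of each maximal ideal containing $\mathfrak b$. Then $Q(p)\in\mathfrak b$.

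By Lemma \ref{complete}, $q=(p-\lambda a,\ z^lc_1Y_1,\ z^lc_2Y_2)$ is a point. Since $Q(Y_1),Q(Y_2)\le3$, the vectors $Y_1,Y_2$ are bounded on $\J_k$ independently of $l$. Take $l$ large.
\end{proof}

\begin{theorem}\label{good}
Fix $k$. For large $n$, every point of $V_k$ is good, and $\Gamma_k$ normalizes $E_n$.
\end{theorem}
\begin{proof}
After increasing $k$, we may assume that $k\ge5$ and that the point $q$ lies in $\Gamma_ke_1$. By Salter's density theorem, stated in Section 1, we may assume that $q$ is congruent to $e_1$ modulo $z^{201}$.

Choose a smooth trivialization of the bundle of points over $\J_k$ in which $e_1$ is constant. In it put $y_s(\theta)=q(s\theta)$ for $0\le s\le1$. This is a path from $e_1$ to $q$ that is continuous in the norm $\sup|\cdot/z^{200}|$. By Lemma \ref{approx}, there are points $e_1=q_0,q_1,\dots,q_N=q$ of $V_{k'}$ with $|q_{i+1}-q_i|\le|z|^{200}$ on $\J_k$. By Theorem \ref{small} and Lemma \ref{transfer}, they are all good. The bounds depend only on $k$.

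The reflections in $e_i-e_n$, for $i<n$, generate $E_n$. A matrix $A\in\Gamma_k$ conjugates them to the reflections in the good roots $Ae_i-e_n$.
\end{proof}

\section{Reduction to Boundedly Many Strands}

In this section $\J=\J_3$, the integer $k'$ is given by Lemma \ref{approx} for $k=3$, and $k'+10\le m\le n$.

\begin{lemma}\label{dense}
Every $A\in\Gamma_m^\Q$ with $A(1)=I$ and $\det A=1$ is a uniform limit on $\J$ of elements of $\Delta_m$. The $\Delta_m$-orbit of any point of $V_m$ comes arbitrarily close on $\J$ to each $e_i$.
\end{lemma}
\begin{proof}
Let $G$ be the closure of $\Delta_m$ in the group of continuous maps $\J\to\GL(m,\mathbb C)$. Let $H$ be a continuous hermitian matrix with $\ep H=0$ and $H(1)=0$. Put $Y_H=iHS/(1+t)$. Then $\exp Y_H$ preserves $S$ and $\ep$, and $gY_Hg^{-1}=Y_{gHg^*}$ for every such isometry $g$.

Suppose that $H$ is supported on the first three indices, and put $g=\exp Y_H$. By Lemma \ref{approx} and Theorem \ref{good}, the reflections in $ge_i-e_m$ lie in $G$. So $gE_mg^{-1}\subset G$. The commutator of $g$ with a block swap gives $g\oplus g^{-1}\oplus I\in G$. For another such $h$ we have $h\oplus I\oplus h^{-1}\in G$, and therefore $[g,h]\in G$.

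The $Y$ with $\exp(\mathbb RY)\subset G$ form a vector space, by the Trotter formula. By the commutator formula, this space contains the brackets of the $Y_H$ supported on the first three indices. Since $\J$ is $3$-definite, the traceless ones among these $Y_H$ are the sections of an $\mathfrak{su}(2)$-bundle that vanish at $1$. So they are sums of brackets. Inserting zeros gives the same for any three indices. The expansion $H=\sum_{i,j\ge2}H_{ij}(e_i-e_1)(e_j-e_1)^T$ now shows that $\exp Y_H\in G$ for every traceless $Y_H$.

Let $U$ be the group generated by all $\exp Y_H$. It normalizes the closed subgroup $G_0\subset G$ generated by the traceless ones. By the Trotter formula, every element of $U$ has the form $g_0\exp Y_{H}$, with $g_0\in G_0$ and $H=\varphi u_1u_1^T$. If its determinant is $1$, then $\varphi=0$.

It remains to show that $A\in U$. An elementary generator is $\exp Y_H$ with $H=\varphi uu^T/Q(u)$ and $e^{i\varphi}=-t$, except that $\varphi$ does not vanish at $t=1$. Change $\varphi$ inside an $m$-definite subarc so that it does. By Lemma \ref{structure}, $A$ then differs from an element of $U$ by a loop in the compact group $\mathrm U(m-1)$, supported on that subarc. After multiplying by $\exp Y_{\varphi u_1u_1^T}$ for a suitable $\varphi$, the loop is null-homotopic. It is then a product of loops near $I$, and these lie in $U$.

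For the last assertion, let $v$ be a point. We may assume $v(1)=e_m$. By Lemma \ref{structure}, $v=Ae_m$ with $A\in\Gamma_m^\Q$. The values at $1$ of the elementary generators are all the rational reflections fixing $\ep$. So we may multiply $A$ by an element of $\Gamma_{m-1}^\Q$ to get $A(1)=I$, and then by an even power of $\sigma_1$ to get $\det A=1$.
\end{proof}

\begin{lemma}\label{crt}
Let $\m_1,\dots,\m_s$ be maximal ideals of $\La$ not containing $z$, with the ideals $\m_i\cap R$ distinct. Let $g_i\in[E_m,E_m]$. Then some $g\in\Delta_m$, arbitrarily close to $I$ on $\J$, is congruent to $g_i$ modulo $\m_i$ for each $i$.
\end{lemma}
\begin{proof}
By Lemma \ref{approx}, take a point $q$ close to $e_1$ that is $e_2$ modulo $\m_1$ and $e_1$ modulo the other $\m_i$. Then $r_{q-e_m}r_{e_1-e_m}^{-1}$ is close to $I$ and trivial modulo the other $\m_i$. Modulo $\m_1$ it is $r_{e_2-e_m}r_{e_1-e_m}^{-1}$, which normally generates $[E_m,E_m]$. Take products of conjugates, and treat each $\m_i$ in turn.
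\end{proof}

\begin{lemma}\label{similar}
For each $k$ there is $k''$ with the following property. Let $f:L_{k''}\to\La$ be $R$-linear, and let $0\ne c_1\in R$. Then there are $0\ne c\in R$ with no factor in common with $c_1$, and an $R$-linear map $\iota:L_k\to\ker f$ with $Q(\iota Y)=c^2Q(Y)$.
\end{lemma}
\begin{proof}
Put $F=\Q(x)$ and diagonalize $Q$ on $L_k\otimes_RF$. The $2k-2$ entries are positive on $(0,1/K)$ for some integer $K$. Put $D=1-(Kx)^6$. Let $B$ be the $R$-span of $u_1,\dots,u_5$ together with $zu_1$, $Y(K^3x^3)$ and $zY(K^3x^3)$, the last three placed in new blocks. As a quadratic module, $B=A_5\perp\ip{x,D,xD}$, where $A_5$ is the root lattice.

Let $\varphi\in F$ be nonnegative on $(0,1/K)$. Substitute $Kx=y^2/(1+y^2)$, use Pourchet's theorem, and average over $y\mapsto-y$. This gives $\varphi=s+s'Kx/(1-Kx)$, where $s$ and $s'$ are sums of five squares. The last term is $D$ times a function that is nonnegative for $x>0$, and we treat that function by substituting $x=y^2$. Hence $B^5\otimes F$ represents $\varphi$.

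Choose $k''$ with $B^{10k}\subset L_{k''}$, and put $M=B^{10k}\cap\ker f$. The orthogonal complement of $M\otimes F$ in $B^{10k}\otimes F$ has dimension at most $2$. Its orthogonal sum with $L_k\otimes F$ therefore embeds in $B^{10k}\otimes F$. By Witt cancellation, $L_k\otimes F$ embeds in $M\otimes F$. It suffices to make the embedding integral at each prime factor $\p$ of $c_1$, and then to take a common denominator $c$.

Suppose that $\p$ has a real zero in $[0,1/K]$. The summands of $Q$ on $B^{10k}$ are nonnegative on that interval, and the weights have at most simple zeros. So every vector with $Q\in R$ is integral at $\p$.

Otherwise $B$ contains a hyperbolic plane over the residue field of $\p$. In odd characteristic use three orthogonal roots, and in characteristic $2$ use $A_2\perp A_2$. In characteristic $0$ use the Hasse--Minkowski theorem, since $x<0$ or $D<0$ at each real place. The submodule $M$ is saturated of corank at most $2$, so it contains $10k-2$ orthogonal hyperbolic planes over the residue field. These lift to the completion by Hensel's lemma. A sum of $2k-2$ hyperbolic planes contains every quadratic lattice of rank $2k-2$. So there is an integral embedding over the completion.

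By Witt's theorem, each local embedding differs from the global one by a product of reflections. We may take the same number of reflections at each $\p$. Approximate the reflecting vectors simultaneously by vectors over $F$. Integrality is an open condition, so the new embedding is integral at every $\p$.
\end{proof}

Call a point $v\in V_m$ \emph{split} if it is not congruent to $\omega_m$ modulo any maximal ideal. If $v$ is congruent to $\beta\omega_m$, then $\beta$ is congruent to $\ip{v,v}=1$ by \eqref{form}. So $v$ is split exactly when the elements $d_i=\ip{u_i,v}$ generate $\La$.

\begin{lemma}\label{descent}
There is a constant $k_0$ such that for $k_0\le m\le n$, the $\Delta_m$-orbit of a split point of $V_m$ contains a split point of $V_{m-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{dense}, we may assume that the point $v$ is very close to $e_{20}$ on $\J$. In particular $v(1)=e_{20}$. Put $\Phi=1+t+\dots+t^{m-3}$.

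\medskip\noindent\emph{Claim. We may also assume that $v_m-1$ and $\Phi$ have no common factor, and that $d_1,\dots,d_4,d_{19}$ generate $\La$.}

\smallskip
We use Lemma \ref{crt}, which keeps $v$ close to $e_{20}$. Over each prime factor of $\Phi$ choose a maximal ideal, so that these ideals are as in that lemma. Modulo each of them, some braid makes $v_m\ne1$. Otherwise, since $\sigma_{m-1}$ adds $d_{m-1}$ to $v_m$, all the $d_i$ would vanish there. Following the braid by a power of $\sigma_1$ puts it in $[E_m,E_m]$. This gives the first condition. We preserve it at each later step by making the move trivial modulo suitable new maximal ideals over the factors of $\Phi$.

Let $i\le4$, and let $\m$ be a maximal ideal containing $d_1,\dots,d_{i-1}$. Modulo $\m$, the vector $v-v_1\omega_m$ is nonzero and vanishes in the first $i$ places. A braid on the later places moves a nonzero coordinate to place $i+1$. This makes $d_i\notin\m$, and we may correct its exponent sum by $\sigma_{m-1}$. So Lemma \ref{crt}, applied to the later places, lets $d_i$ avoid any finite set of such ideals allowed in that lemma, without changing $d_1,\dots,d_{i-1}$.

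First make $d_1\ne0$. Then make $d_2$ avoid one maximal ideal over each prime factor of $d_1$ other than $z$. Only finitely many primes now contain $d_1$ and $d_2$ but not $z$, and they are maximal. Let $d_3$ avoid one of them over each maximal ideal of $R$, and let $d_4$ avoid those that still contain $d_3$. Since $d_{19}(1)=-1$, the claim follows.

\medskip
Let $\mathcal B$ be the finite set of maximal ideals that contain $\Phi$ and $v_m-1$ but not $z$. We construct a point $p$ of bounded support such that
\begin{equation}\label{goal}
\ip{p,v}=0,\qquad p\ne\omega_m-tv\ \text{ modulo each }\m\in\mathcal B .
\end{equation}

Apply Lemma \ref{similar} with $k=k(\J)$ and $f=\ip{\cdot,v}$ on two disjoint blocks after place $20$. We obtain maps $\iota_1,\iota_2$ whose scales $c_1,c_2$ have no common factor. Multiplying each by a suitable factor as it is chosen, we may assume that both scales lie in every $\m\in\mathcal B$. Let $\mathfrak b$ be as in Lemma \ref{complete}, and put
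\[
\mathcal A=\{y\in V_{20}:\ep(y)=1,\ \ip{y,v}=0\},\qquad M=\{y\in L_{20}:\ip{y,v}=0\}.
\]
By the claim, some $y_0\in L_{20}$ has $\ip{y_0,v}=1$. So $y\mapsto y-\overline{\ip{y,v}}y_0$ is a linear projection onto the kernel of $\ip{\cdot,v}$ that preserves $\ep$. Using it, we may apply Lemma \ref{weier} inside $\mathcal A$ and $M$.

Let $\p\supset\mathfrak b$ be a maximal ideal of $R$, with residue field of order $q$. As in Lemma \ref{similar}, $L_{20}/\p L_{20}$ contains three orthogonal hyperbolic planes. So $M/\p M$ contains one. Hence the smooth zeros of $Q$ make up at least $q^{-2}$ of $\mathcal A$ modulo $\p$. The inequalities in \eqref{goal}, imposed on the first $20$ coordinates, exclude a proportion of at most $2q^{-18}$. Choose a remaining zero and lift it by Hensel's lemma.

Subtracting small continuous multiples of $u_{19}$ from $e_1$ and $u_1$ makes them orthogonal to $v$. Approximating these families, we get $p_0\in\mathcal A$ close to $e_1$ and $a\in M$ close to $u_1$, with equality at $t=1$. We take $p_0$ to have the chosen residues, so that $Q(p_0)\in\mathfrak b$. By Lemma \ref{complete},
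\[
p=p_0-\lambda a+z^l\iota_1Y_1+z^l\iota_2Y_2
\]
is a point satisfying \eqref{goal}.

By Theorem \ref{good}, some $g\in\Delta_m$ of bounded support sends $p$ to $e_1$. We choose $k_0$ larger than this bound and than $k'+20$. Then $gv=(0,v')$, where $v'\in V_{m-1}$ is a point with last coordinate $v_m$.

Suppose that $v'$ is congruent to $\omega_{m-1}$ modulo $\m$. Then $z\notin\m$, because $v'(1)$ is a basis vector. Applying $\ep$ gives $\Phi\in\m$. Hence $v_m=t^{m-2}=1$ modulo $\m$, so $\m\in\mathcal B$. But $t\,gv=\omega_m-e_1$ modulo $\m$, which contradicts \eqref{goal}. So $v'$ is split, and we delete the zero.
\end{proof}

\begin{corollary}\label{abelian}
For large $n$, we have $\Gamma_n=E_n\Gamma_{k_0}$. The subgroup $E_n$ is normal in $\Gamma_n$, and the quotient is abelian.
\end{corollary}
\begin{proof}
Let $k_0\le m\le n$ and $A\in\Gamma_m$. The point $Ae_m$ is split. By Lemma \ref{descent} and Theorem \ref{good}, it lies in $\Delta_me_m$. So $\Gamma_m=\Delta_m\Gamma_{m-1}$, and the first assertion follows. Normality follows from Theorem \ref{good}. Finally, $\Gamma_{k_0}$ commutes with its conjugate by a block swap.
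\end{proof}

\section{Proof of Theorem 1.1}

Let $\kappa:\Gamma_n\to\Gamma_n/E_n$ be the quotient map, written additively. We show that $\kappa$ depends only on a linking form, and then trivialize that form by crossing changes.

Let $X:\La^r\to L_k$ be linear. Let $w\in\GL(r,\Q(t))$ be such that $W=w^{-1}$ is over $\La$ and $w+tw^*=X^*SX$. By \eqref{form},
\[
A(X,w):=I-XWX^*S
\]
lies in $\Gamma_k$. Conversely, if $X$ is injective, the relation $w+tw^*=X^*SX$ follows from $A(X,w)\in\Gamma_k$. For $P\in\GL(r,\La)$ we have
\begin{equation}\label{wall}
A(XP,P^*wP)=A(X,w),\qquad A\bigl((X,X'),\mat{w&0\\ *&w'}\bigr)=A(X',w')A(X,w).
\end{equation}
If $G=w+tw^*$, then $W^*w=W^*G-t$ and $wW^*=GW^*-t$ are over $\La$, and likewise their inverses. So $(a,b)\mapsto a^*wb\in\Q(t)/\La$ is a nonsingular form on $\coker W$. We call it the \emph{linking form} of $w$.

\begin{definition}
A \emph{forest} is a linearly independent system of integer vectors $e_i-e_j$. A \emph{realization} of a matrix $G$ is a split injection $X:\La^r\to L_k$, with $k$ bounded, such that $X^*SX=G$ and $X(1)$ is a forest.

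Let $X_0$ be a subsystem of $(u_1,u_2,\dots)$. Let $w_0$ be the integer upper unitriangular matrix with $w_0+tw_0^T=X_0^*SX_0$. A \emph{datum of type $w_0$} is a matrix $w$ such that $w^{-1}$ and $w+tw^*$ are over $\La$, $w(1)=w_0$, and $w$ is near $w_0$ on $\J$. A \emph{realization of $w$} is a realization $X$ of $w+tw^*$ such that $X(1)$ is obtained from $X_0$ by permuting coordinates.
\end{definition}

All data will have size at most $100k_0$. The word \emph{near} refers to tolerances depending only on $k_0$. Each lemma below may need a smaller tolerance than those it uses. We fix these finitely many tolerances first. We then fix an arc $\J\subset\J_3$ on which $|z|$ is much smaller than all of them.

\begin{lemma}\label{extend}
Let $G=tG^*$ be a matrix over $\La$ of bounded size, with $G/(1+t)$ positive definite on $\J$. Let $Z_0$ be a forest of bounded support with Gram matrix $G(1)$. Then every realization of a leading principal block of $G$ that agrees with $Z_0$ at $t=1$ extends to a realization $Z$ of $G$ with $Z(1)=Z_0$.
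\end{lemma}
\begin{proof}
Add one column $y$ at a time. Take $k$ larger than all the supports so far, and pass to a $k$-definite subarc. The earlier columns $Z'$ are split, so $Z'^*S$ is surjective on $L_k$. The prescribed pairings with $Z'$ therefore define a coset of a direct summand. By positivity, the equation for $Q(y)$ defines a bundle of spheres of positive radius in this coset. Choose a continuous section with the given value at $t=1$.

Since $Z_0$ is a forest, some integer vector with sum zero is orthogonal to $Z'(1)$ and has product $1$ with $y(1)$. Extend it to a continuous field in the summand along which $Q$ has derivative $1$. Approximate the section and the field by Lemma \ref{weier}, and apply Lemma \ref{complete} with $c_1=c_2=1$. The resulting column has a coordinate $-z^l$ in a new place. So the columns are independent modulo each maximal ideal not containing $z$. Modulo the other maximal ideals they form a forest.
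\end{proof}

\begin{lemma}
Every datum $w$ has a realization $X$. The class $\kappa(w):=\kappa(A(X,w))$ does not depend on $X$.
\end{lemma}
\begin{proof}
Existence follows from Lemma \ref{extend}. Let $X$ and $X'$ be realizations, moved to disjoint blocks, and put $G=w+tw^*$. The forests $X(1)$ and $X'(1)$ are copies of the same union of paths. Let $X_1$ be a third copy. Each of its paths starts at the first vertex of the corresponding path of $X(1)$, ends at the last vertex of that of $X'(1)$, and has new inner vertices. The union of the three copies is a forest.

Put $U=(X(1)-X_1)^TX(1)$. Then $U=P^TP$, where $P$ is $X(1)$ with the zero rows and the rows of the first vertices removed. So $U$ is unimodular. Define $U'$ likewise from $X'$. By Lemma \ref{extend}, there is a realization $X''$ of $G$ with
\[
X''^*SX=G-U,\qquad X''^*SX'=G-U'.
\]
Indeed, the joint Gram matrix is near that of the forest, so it is positive. Now $A(X-X'',U)$ is an element of $\Gamma_n$ that sends $X$ to $X''$, and similarly for $X'$. So $A(X,w)$ and $A(X',w)$ are conjugate.
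\end{proof}

By \eqref{wall}, $\kappa$ is additive on direct sums, and $\kappa(P^*wP)=\kappa(w)$ if $P(1)=I$ and both are data. Also $\kappa(w_0)=0$, because $A(X_0,w_0)$ is a product of the $\sigma_i$.

\begin{lemma}\label{block}
Let $w$ be a datum of size $r$. Let $B=WB_1$, and let $B_1$ and $\Psi$ be matrices over $\La$ of sizes $r\times s$ and $s\times r$. Suppose that $\Psi(1)=0$, that $\Psi$ is near $0$, and that $U=I+\Psi B$ is invertible over $\La$. Suppose also one of the following.
\begin{description}
\item[(a)] We have $s=r$ and $B=-Ww_0$.
\item[(b)] We have $s=1$ and $w_0=I$. There is a vector $b=e_j$ or $b=e_j-e_i$ such that $B(1)\in\{0,b\}$, and $B$ is near the segment $[0,b]$ at every $t\in\J$.
\end{description}
Then $w'=(I+B\Psi)^*w$ satisfies $\kappa(w)=\kappa(w')+\kappa(U)$.
\end{lemma}
\begin{proof}
Put
\[
\hat w=\begin{pmatrix}w&0\\ \Psi-B^*w&I\end{pmatrix},\qquad
P=\begin{pmatrix}B&I\\ I&-\Psi\end{pmatrix},\qquad\text{so that}\qquad
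P^*\hat wP=\begin{pmatrix}U&0\\ *&w'\end{pmatrix}.
\]
Here $B^*w$ is over $\La$, and $P$ is invertible because $U$ is.

At $t=1$, the matrix $\hat w+t\hat w^*$ is the Gram matrix of a forest extending $X_0$. In case (a), add for each $u_i$ in $X_0$ the vector $e_{i'}-e_{i+1}$, with $i'$ new. In case (b), add one edge that meets none, one or two of the disjoint edges of $X_0$. On $\J$ the matrix is near a convex combination of such Gram matrices, so it is positive. By Lemma \ref{extend}, a realization of $w$ extends to a realization $\hat X$ of $\hat w+t\hat w^*$. The two blocks of $\hat X$ realize $w$ and $I$. The two blocks of $\hat XP$ realize $U$ and $w'$. Now use \eqref{wall}.
\end{proof}

We need to divide deformations into algebraic steps. For $M,N\ge1$, put $\gamma_k=z^k(1-x)^M$ if $0\le k<N$, and $\gamma_k=z^k$ if $k\ge N$. The norms $|\gamma_k|^2$ span $R$ over $\Z$. Choosing $N$ and then $M$ large makes $\sup|z\gamma_0|+\sum_{k\ge1}\sup|\gamma_k|$ arbitrarily small on $\J$. Note that $0\le\gamma_0\le1$.

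\begin{lemma}\label{steps}
Let $\mathcal N$ be an $R$-module of matrices over $\La$, with a finite set of generators $a$. Consider a path in the uniform closure of $z\mathcal N$ on $\J$, with ends in $z\mathcal N$. It can be followed arbitrarily closely by a finite sequence with the same ends, whose differences have the form $\pm z|\gamma_k|^2a$ with $N$ and $M$ arbitrarily large.
\end{lemma}
\begin{proof}
Approximate the path by a polygon with vertices in $z\mathcal N$. Write a side as $\sum n_{k,a}z|\gamma_k|^2a$ with $n_{k,a}\in\Z$. Follow it with the coefficients $\lfloor sn_{k,a}\rfloor$, for $0\le s\le1$, changing one at a time. The error is at most $\sum_{k,a}\sup|z\gamma_k^2a|$.
\end{proof}

\begin{lemma}\label{unimodular}
If a datum $w$ of type $I$ lies in $\GL(r,\La)$, then $\kappa(w)=0$.
\end{lemma}
\begin{proof}
The $1\times1$ data $1$ and $t$ give $\sigma_1$ and $\sigma_1^{-1}$. Lemma \ref{block}(a) with $B\Psi=t^{-1}-1$ gives $\kappa(t^k)-\kappa(t^{k+1})=\kappa(t^{-1})$. So $\kappa(t^k)=0$ whenever $t^k$ is near $1$. We may assume $r\ge3$. Write $w=g\cdot\operatorname{diag}(t^k,1,\dots,1)$, where $g\in\SL(r,\La)$, $g(1)=I$, and $g$ is near $I$.

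For $f\in z\La$ consider the matrices
\[
x_{ij}(f)=I+fe_ie_j^T,\qquad y_{ij}(f)=I+f(e_i+e_j)(e_j-e_i)^T .
\]
We claim that $g$ is a product of these. Let $H$ be generated by the $x_{ij}(f)$ with $f\in z\La$ and the diagonal matrices of determinant $1$ whose entries are powers of $t$. It is contained in the group generated by the $x_{ij}(f)$ and $y_{ij}(f)$, because
\[
y_{12}(z)=x_{21}(1)x_{12}(z)x_{21}(-1)=x_{21}(\bar z)\operatorname{diag}(t,t^{-1})\,x_{12}(-\bar z).
\]
The matrices $x_{ji}(\pm1)$ normalize $H$. Only the conjugates of $x_{ij}(f)$ need comment. For $f=\pm z$ use the displayed identity and its conjugate by $\operatorname{diag}(1,-1)$. For $f=f_1f_2$ with $f_1,f_2\in z\La$, use $x_{ij}(f)=[x_{ik}(f_1),x_{kj}(f_2)]$. By Suslin's theorem \cite{Su}, elementary matrices generate $\SL(r,\La)$. Hence $\SL(r,\La)=H\cdot\SL(r,\Z)$, and $g\in H$.

Replace each parameter $f(e^{i\theta})$ in the product by $f(e^{is\theta})$, for $0\le s\le1$. The product becomes $g(e^{is\theta})$, which stays near $I$. Follow this path of parameters by Lemma \ref{steps}, with generators $1$ and $t$. Each step multiplies the datum on the left by
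\[
I\pm t^cz|\gamma_k|^2\phi\psi,\qquad \psi\phi=0,\quad c\in\{0,1\}.
\]
The column $\phi$ and the row $\psi$ come from conjugation by a partial product. So they are uniformly bounded on $\J$. For small $\theta$, the row $\psi$ is uniformly close to $\psi(1)$, which is $e_j^T$ or $(e_j-e_i)^T$. Apply Lemma \ref{block}(b) with $B=\gamma_k\psi^*$ and $\Psi^*=\pm t^cz\gamma_k\phi$. Here $U=1$, so $\kappa$ does not change.
\end{proof}

\begin{lemma}\label{markov}
Data with isometric linking forms have the same value of $\kappa$.
\end{lemma}
\begin{proof}
Let $w$ and $w'$ have types $w_0$ and $w_0'$. Let $\pi$ and $\pi'$ be the projections to the common module. Choose $T$ with $\pi T=\pi'$. We may add any right multiple of $W$ to $T$. Since $W$ is invertible on $\J$ and $W(1)$ is unimodular, Lemma \ref{weier} makes $T$ small with $T(1)=0$. After congruence by $\mat{I&T\\0&I}$, the datum $w\oplus w_0'$ presents the linking form through $(\pi,\pi')$. Do the same for $w_0\oplus w'$.

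We may therefore assume that the types agree and that $C=w'-w$ is over $\La$. Then $w'W=I+CW$ has inverse $I-CW'$ over $\La$. Put $B=-Ww_0$ and $\Psi=-w_0^{-1}wW^*C^*$, so that $(I+B\Psi)^*=w'W$. Apply Lemma \ref{block}(a) and Lemma \ref{unimodular}.
\end{proof}

A \emph{presentation} is a square matrix $\Theta$ over $\La$, of any size, such that $\Theta^*=-t\Theta$, $\Theta(1)$ is unimodular, and $|\det\Theta|$ is near $1$ on $\J$. It defines the form $a^*\Theta^{-1}b$ on $\coker\Theta$.

\begin{lemma}\label{exist}
Let $\Theta$ be a presentation. Let the $r$ columns of $F$ generate $\coker\Theta$, where $2\le r\le3k_0$. Suppose that $\Xi=F^*\Theta^{-1}F$ is near $0$ and $\Xi(1)=0$. Then there is a datum $w$ of type $I_{2r}$ whose upper left block is $I+\Xi$ and whose other blocks are over $\La$. Its linking form is that of $\Theta$.
\end{lemma}
\begin{proof}
Projective $\La$-modules are free \cite{Sw}. So by Schanuel's lemma, the kernel of $\La^r\to\coker\Theta$ has a basis $P$, and $\det P$ is a unit times $\det\Theta$. The module $\{(y,a):\Theta y=Fa\}$ is a direct summand. The map $(y,a)\mapsto(F^*y,a)$ is injective on it modulo every maximal ideal, because $(\Theta^*,F)$ is surjective. So $\mat{\Xi P\\P}$ is a split injection. Then so is $Z=\mat{(I+\Xi)P\\zP}$, since $P(1)$ is unimodular and $\Xi(1)=0$.

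Complete $Z$ to an invertible matrix $(Z,Z')$, and write $\mat{0\\I}=Z\alpha+Z'\beta$. Then $\det\beta$ is a unit times $\det(I+\Xi)\det\Theta$. Since $\det\Theta$ is a unit times a real polynomial, $\det\beta$ is near a unit on $\J$, with equality at $t=1$.

A path in $\SL(r,\mathbb C)$ starting at $I$ is a product of paths $x_{ij}(f)$ and $y_{ij}(f)$ with $f$ continuous and $f(1)=0$. So Lemma \ref{weier} gives $\tilde\beta\in\GL(r,\La)$ with $\beta^{-1}\tilde\beta$ near $I$, and equal to $I$ at $t=1$. It also gives $\tilde\alpha$ arbitrarily close to $\alpha\beta^{-1}\tilde\beta$, with the same value at $1$. Put $Z''=Z\tilde\alpha+Z'\tilde\beta$ and $w=(ZP^{-1},Z'')$. Then $w$ is near $I$, $w(1)=I$, and $w^{-1}=(P\oplus I)(Z,Z'')^{-1}$ is over $\La$. Finally $\Xi+t\Xi^*=0$, so $w+tw^*$ is over $\La$.
\end{proof}

Suppose that $\coker\Theta$ can be generated by $2k_0$ elements. Adding columns in the image of $\Theta$, we can make the generators arbitrarily small on $\J$ and zero at $t=1$. So Lemmas \ref{exist} and \ref{markov} define a class $\kappa(\Theta)$, which depends only on the linking form.

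\begin{lemma}\label{crossing}
Let $\Theta$ and $\Theta'=\Theta+\bar z\phi\phi^*$ be presentations whose cokernels can be generated by $2k_0$ elements. Suppose that $\phi^*\Theta^{-1}\phi$ is near $0$ and vanishes at $t=1$. Then $\kappa(\Theta')=\kappa(\Theta)$.
\end{lemma}
\begin{proof}
Let $F$ consist of $\phi$ followed by $2k_0$ very small generators vanishing at $1$. Take $w$ from Lemma \ref{exist}, and a realization $X$. Pad $F$ with zero columns, so that $w=\Xi+b$ with $\Xi=F^*\Theta^{-1}F$, $b$ over $\La$ and $b_{11}=1$.

Put $e=e_1$, $u=Xe$, $\beta=b^*e$ and $D=1+\bar z\Xi_{11}$. The root $u$ realizes the datum $1$, so $\kappa(r_u)=0$. We have $r_u^{-2}=I-t^{-1}\bar z\,uu^*S$. Hence $A(X,w)r_u^{-2}=A(X,w')$, where $w'^{-1}=W(I-\bar zw^*ee^*)$. Inverting gives
\[
w'=w+\bar z\,(t\beta-\Xi e)(e^*\Xi+\beta^*)/D ,
\]
which is again a datum. On the other hand, $\Xi':=F^*\Theta'^{-1}F=\Xi-\bar z\,\Xi ee^*\Xi/D$. With $P=I-\bar ze\beta^*$, expansion gives
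\[
w'=P^*\Xi'P+b-z\beta\beta^* .
\]
Here $\det P=t^{-1}$, and $F$ generates $\coker\Theta'$ because it contains $\phi$. So $w'$ has the linking form of $\Theta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{abelian}, it suffices to show that $\kappa(A)=0$ for $A\in\Gamma_{k_0}$. Put $r=k_0$ and $X_0=(u_1,\dots,u_{r-1})$. By Lemma \ref{structure}, $\det A$ is a power of $-t$. So by Lemma \ref{dense}, after multiplying $A$ by an element of $\Delta_r$, we may assume that it is arbitrarily close to $A(X_0,w_0)$ on $\J$. The matrix $A-I$ has image in $L_r$ and kills $\omega_r$. The map $X_0^*S$ is surjective with kernel $\La\omega_r$. Hence $A=A(X_0,w)$ for a datum $w$.

We use the classical realization theorem for Blanchfield forms \cite{Tr,Ke,Le}; see also \cite{Ra}. Let $M$ be the cokernel of a square matrix over $\La$ whose determinant is $\pm1$ at $t=1$. Then every nonsingular hermitian form $M\times M\to\Q(t)/\La$ is isometric to $\bar z\,a^*\Theta^{-1}b$ on $\coker\Theta$. Here $\Theta=\Sigma-t^{-1}\Sigma^T$ for an integer matrix $\Sigma$ with $\Sigma-\Sigma^T$ unimodular. The element $\bar z$ is invertible on $\coker W$, and $\bar z$ times the linking form of $w$ is hermitian. So the linking form of $w$ is that of a presentation $\Theta$, with $|\det\Theta|=|\det W|$ on $\J$. Thus $\kappa(A)=\kappa(\Theta)$.

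The size of $\Theta$ is not bounded, so we put it in a band form, as in the Lanczos process. Adding summands $\mat{0&-t^{-1}\\1&0}$, assume that it has $2N\ge4$ blocks of size $r$. Let $\Theta_0$ have blocks $I$ just below the diagonal, $-t^{-1}I$ just above it, and $0$ elsewhere. It is invertible over $\La$. Unimodular skew forms over $\Z$ of equal rank are congruent, so we may assume $\Theta(1)=\Theta_0(1)$.

\medskip\noindent\emph{Claim. After a congruence that is trivial at $t=1$, the matrix $\Theta-\Theta_0$ is block diagonal, with blocks of size $r$ and a last block of size $2r$.}

\smallskip
We use two facts. First, let $(F,H)$ be a surjective matrix with at least $r+2$ rows, where $F$ has $r$ columns and $F(1)$ is split injective. Then $F+zHT$ is split injective for some $T$. This follows column by column from the basic element theorem \cite[Theorem A]{EE}, in the following form. Let $f$ be an element and $N'$ a submodule of a projective $\La$-module. Suppose that together they span a space of dimension at least $3$ at every prime, and that $f$ is nonzero at the primes containing $z$. Then some element of $f+zN'$ is nonzero at every prime.

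Second, two split injections with the same value at $1$ differ by an invertible matrix $P$ with $P(1)=I$. This holds because their cokernels are free.

The module $\coker\Theta$ has $r$ generators, and we may take them to be $\mat{I\\0}$ at $t=1$. By the two facts, after a congruence the first $r$ basis vectors generate it. This means that the rows $(\Theta_{21},\Theta_{22})$ below the first block form a surjective matrix. By the first fact, a congruence by $\mat{I&0\\zT&I}$ makes $\Theta_{21}$ split injective. By the second, a congruence by $I\oplus P$ makes $\Theta_{21}=\mat{I\\0}$. Now the first $r$ basis vectors generate $\coker\Theta_{22}$. Repeat the argument on $\Theta_{22}$; the later congruences leave $\Theta_{21}$ unchanged. We can continue until the remaining block has size $2r$. This proves the claim.

\medskip
Every matrix of this shape has a unitriangular submatrix omitting only $2r$ rows and $2r$ columns. So its cokernel can be generated by $2k_0$ elements. For $0\le s\le1$ put $\lambda=e^{-i(1-s)\theta/2}$, let $D_s$ act on the $k$-th block of size $r$ by $\lambda^k$, and define
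\[
\Theta_s(e^{i\theta})=\lambda\,D_s^*\,\Theta(e^{is\theta})\,D_s .
\]
This is a path from $\Theta_0$ to $\Theta$. Along it $\Theta_s^*=-t\Theta_s$, and $|\det\Theta_s|$ stays near $1$. The difference $\Theta_s-\Theta_0$ has the block shape of the claim and vanishes at $t=1$.

The hermitian matrices of that shape are spanned over $R$ by matrices $aa^*$, where $a$ is $e_i$, $e_i+e_j$ or $e_i+te_j$ inside one block. By Lemma \ref{steps}, we can follow the path by presentations whose differences are $\pm\bar z\phi\phi^*$ with $\phi=\gamma_ka$. For each such presentation $\Theta'$, the function $a^*\Theta'^{-1}a$ is uniformly bounded on $\J$. It vanishes at $t=1$, since $\Theta_0(1)$ is skew, and it is uniformly small for small $\theta$. For the other $\theta$, the factor $|\gamma_k|^2$ is small. So Lemma \ref{crossing} applies at each step. All the data involved have size bounded in terms of $k_0$, so the condition on $n$ does not depend on $A$.

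We conclude that $\kappa(A)=\kappa(\Theta)=\kappa(\Theta_0)$. The linking form of $\Theta_0$ is trivial, so $\kappa(\Theta_0)=\kappa(I)=0$ by Lemma \ref{markov}. Therefore $E_n=\Gamma_n$.
\end{proof}

\end{document}
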